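\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\ep}{\epsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title[Grid peeling of smooth convex curves]{Grid peeling of smooth convex curves:\\ Rate of convergence to the affine flow\\ and zeros of the zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Grid peeling repeatedly removes the vertices of the convex hull of the grid points lying in a convex region. We estimate its distance to the affine curve-shortening flow when the mesh $1/n$ tends to $0$. For every smooth closed convex curve with positive curvature, the error is $O(n^{-1/3+\delta})$ for all $\delta>0$, up to the extinction time. This is the exponent found by Rote, R\"uber and Saghafian for parabolas. We then ask whether it can be improved for the circle. We prove that it can if and only if the Riemann zeta function has no zero in some half-plane $\Re s>1-a$, $a>0$.
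\end{abstract}

\maketitle

\section{Introduction}
Given a compact convex set $K\subset\R^2$ and a real number $n\ge1$, we consider the \emph{grid peeling} of $nK$, that is, the sequence of lattice polygons
\begin{equation}\label{peel}
\left\{\begin{array}{l}
P_{k+1}=\conv\big((P_k\cap\Z^2)\setminus\{\text{vertices of }P_k\}\big),\quad k\ge0,\\[2pt]
P_0=\conv(nK\cap\Z^2),
\end{array}\right.
\end{equation}
under the following assumption:
\begin{itemize}
\item[(K)] $\partial K$ is a $C^\infty$ curve with positive curvature.
\end{itemize}
The process is monotone: an inclusion between two initial sets is preserved at every step.

Har-Peled and Lidick\'y \cite{hl} showed that a square is exhausted after a number of steps of order $n^{4/3}$; the order in higher dimensions was recently found by Yan \cite{y}. Eppstein, Har-Peled and Nivasch \cite{ehn} conjectured that, for $k\sim tn^{4/3}$, the polygon $P_k/n$ approaches the evolution of $K$ by the affine curve-shortening flow. For random points in place of the grid, such a limit theorem is due to Calder and Smart \cite{cs}. We write the flow in terms of the support function $H(t,\theta)$ of the moving set $K_t$:
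\begin{equation}\label{flow}
\left\{\begin{array}{l}
H_{\theta\theta}+H=c\,v^{-3},\quad v=-H_t,\\
K_0=K,
\end{array}\right.
\qquad c=\frac{2\zeta(3)}{\pi^2}.
\end{equation}

\begin{thm}[Andrews, \cite{an}; see also \cite{st}]\label{andrews}
Assume (K). Then \eqref{flow} has a unique smooth solution on a finite maximal interval $[0,T)$. As $t\to T$, the set $K_t$ shrinks to a point and, rescaled about this point to have constant area, converges smoothly to an ellipse.
\end{thm}

The value of $c$ comes from the following result.

\begin{thm}[Rote--R\"uber--Saghafian, \cite{rrs}]\label{parabola}
Let $K$ be the region above a parabola $y=ax^2/2+bx+b'$, $a>0$. Let $t>0$ and $k=\lfloor tn^{4/3}\rfloor$. The vertical distance between $\partial P_k/n$ and the parabola raised by $(ca)^{1/3}t$ is $O(n^{-1/3}\log n)$.
\end{thm}

Its proof uses explicit polygons which peeling reproduces up to a vertical translation. The extension to other convex curves, starting with the circle, is left open in \cite{rrs}. To our knowledge, no error estimate has been published for any closed curve. We address two questions:
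\begin{itemize}
\item Does the exponent $1/3$ of Theorem \ref{parabola} hold for closed curves?
\item Is it the best possible one for the circle?
\end{itemize}

Theorem \ref{main} answers the first question positively for all sets satisfying (K). Our approach has some resemblance to the way Achdou and Patrizi \cite{ap}, building on Barles \cite{b}, obtain a rate for Hamilton--Jacobi equations which are periodic in $u/\ep$. They pass to the graph of the unknown and to a staircase function of it. The oscillation in the unknown then becomes an oscillation in an additional space variable, which can be handled by an approximate corrector.

Let us explain formally why a similar structure appears here. Set $\ep=n^{-1/3}$. A lattice line with primitive normal $w$ loses its two extreme points at each step during which it supports $P_k$. If this lasts $J$ steps, the corresponding edge consists on average of $J-1$ or $J$ lattice segments. When the normal velocity is $v=1/\rho$, the number $J$ is about $\rho/(\ep|w|)$. Thus the rescaled edge has mean length
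\begin{equation}\label{stair}
\ep^3|w|\Big\lfloor \frac{\rho}{\ep|w|}\Big\rfloor ,
\end{equation}
a staircase function of the unknown $\rho$ divided by $\ep$. The polygons of \cite{rrs} are built with exactly these multiplicities. Now let $D$ be the region enclosed by the polar graph of $\rho$. The integer part in \eqref{stair} counts the nonzero points of $\ep\Z^2\cap D$ on the ray through $w$. So the oscillation is carried by a measure on $\ep\Z^2$ which does not depend on the unknown, and we obtain a corrector by transporting Lebesgue measure onto it.

Since \eqref{stair} only describes time averages, we cannot use the maximum principle as in \cite{ap}. We replace it with an energy inequality for the process \eqref{peel} itself, Proposition \ref{energy}, in the spirit of Minty's monotonicity method.

Theorem \ref{disc} answers the second question: for the circle, an exponent larger than $1/3$ is possible if and only if the real parts of the zeros of $\zeta$ stay away from $1$. These zeros are known to govern the number of primitive lattice points in convex domains \cite{hn} and the number of convex lattice chains \cite{be}. They enter here because the law \eqref{stair} can be solved exactly by a second peeling process, acting on $D$.

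Section \ref{sec:rate} contains the error estimate and Section \ref{sec:disc} the study of the circle. Two estimates on lattice points are proved in the Appendix.

\section{An error estimate for smooth convex curves}\label{sec:rate}
\subsection{The main result}
Set $K_t=K$ for $t<0$ and $K_t=\emptyset$ for $t\ge T$. We measure the error by the infimum $\cE_K(n)$ of the numbers $\lambda>0$ such that
\[
nK_{t_k+\lambda}\cap\Z^2\subset P_k\subset nK_{t_k-\lambda}\quad\text{for all }k\ge0,\qquad\text{where } t_k=kn^{-4/3}.
\]

\begin{thm}\label{main}
Assume (K). For every $\delta>0$ there exists a constant $C$, independent of $n\geq 1$, such that
\[
\cE_K(n)\le Cn^{-\frac13+\delta}.
\]
In particular, the number of nonempty polygons $P_k$ is $Tn^{4/3}+O(n^{1+\delta})$, and for every $T'<T$ the Hausdorff distance satisfies
\[
\max_{t_k\le T'}d_H(P_k/n,K_{t_k})=O(n^{-\frac13+\delta}).
\]
\end{thm}

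\begin{rem}{\em An arbitrary convex body lies between two nearby bodies satisfying (K). For such a body, monotonicity then gives the convergence conjectured in \cite{ehn}, but we do not obtain a rate.}
\end{rem}

\subsection{Preliminary results}
Throughout the paper, $\delta>0$ is small and fixed,
\[
\ep=n^{-1/3},\qquad t_k=k\ep^4,\qquad \eta=\ep^{1-\delta},
\]
and $\ep$ is small. The letter $C$ denotes positive constants independent of $\ep$, and $w$ runs over the primitive vectors of $\Z^2$.

A function $f(\theta)$ on the circle is identified with its extension $f(y)=|y|f(\arg y)$ to the plane. We set
\[
Lf=f''+f,\qquad A(f)=\frac12\la Lf,f\ra=\frac12\int_0^{2\pi}(f^2-f'^2)\,d\theta .
\]
If $f$ is the support function of a convex set, then $Lf$ is a nonnegative measure whose mass is the perimeter, and $A(f)$ is the area. The kernel of $L$ consists of the first harmonics. We denote by $L^{-1}$ the operator which vanishes on them and inverts $L$ on the other Fourier modes. It is the convolution with a Lipschitz function whose derivative has bounded variation. Hence, for a measure $\nu$,
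\begin{equation}\label{green}
\begin{split}
\|L^{-1}\nu\|_\infty&\le C\sup\{\la\nu,f\ra:\|f\|_{W^{1,\infty}}\le1\},\\
\|L^{-1}\nu\|_{W^{1,\infty}}&\le C\sup\{\la\nu,f\ra:\|f\|_{W^{1,1}}\le1\}.
\end{split}
\end{equation}

Let $h_k$ be the support function of $P_k/n$. Let $m_k(w)+1$ be the number of lattice points on the face of $P_k$ with outer normal $w$, and let $d_k(w)=n(h_k-h_{k+1})(w)$, a nonnegative integer. Then
\begin{equation}\label{Lh}
\la Lh_k,f\ra=\ep^3\sum_wm_k(w)f(w).
\end{equation}
Only the endpoints of a face are removed. Therefore
\begin{equation}\label{rule}
m_k(w)\ge2\ \Rightarrow\ m_{k+1}(w)=m_k(w)-2,\qquad m_k(w)\le1\ \Rightarrow\ d_k(w)\ge1 .
\end{equation}

\begin{lem}\label{apriori}
Let $Q$ be a compact convex set of diameter at most $B$ containing a disc of radius $1/B$, and let $h_Q$ be its support function. There exist $t_*,C>0$, depending only on $B$, such that the peeling of $nQ$ satisfies, for $t_k\le t_*$,
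\begin{itemize}
\item[(i)] $\|h_0-h_Q\|_\infty\le C\ep^3$ and $\|h_0-h_Q\|_{H^1}\le C\ep^{3/2}$;
\item[(ii)] $P_k$ has nonempty interior and $\|h_{k+1}-h_k\|_\infty\le C\ep^3$;
\item[(iii)] $\|h_k-h_0\|_\infty\le C(t_k+\ep^3)^{1/2}$.
\end{itemize}
\end{lem}
\begin{proof}
Consider a convex set of diameter at most $Bn$ and area at least $n^2/C$. By homothety from the inscribed disc, each of its points lies within distance $Cs$ of a disc of radius $s$ contained in the set, for every $s\le n/C$. An open unit disc contains a lattice point, so the choice $s=1$ gives the first bound in (i). The second one follows from $\|f\|_{H^1}^2=2\|f\|_2^2-\la Lf,f\ra$.

A convex lattice polygon of perimeter $O(n)$ has $O(n^{2/3})$ vertices \cite{j}, and its area differs by $O(n)$ from its number of lattice points. Thus $|P_0\setminus P_k|\le Cn^2(t_k+\ep^3)$, and $|P_k|\ge n^2/C$ if $t_*$ is small. Interior lattice points are not removed, so the choice $s=1$ in $P_k$ gives (ii). Finally, $P_0\setminus P_k$ contains a disc of radius $d_H(P_0,P_k)/C$, which gives (iii).
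\end{proof}

We now introduce the measure which carries the oscillation. For $\xi=\ep z$ with $z\in\Z^2\setminus\{0\}$, let
\[
\mu_\ep(\xi)=\frac{\ep^2}{\gcd z}.
\]
Let $g$ be the multiplicative function with $g(p^i)=p^{-i}-p^{1-i}$ on prime powers. Then $|g|\le1$ and
\begin{equation}\label{g}
\frac1{\gcd z}=\sum_{d\mid z}g(d),\qquad \sum_{d\ge1}\frac{g(d)}{d^2}=\frac{\zeta(3)}{\zeta(2)}=3c .
\end{equation}
A \emph{weight} is a finitely supported function $\omega:\ep\Z^2\setminus\{0\}\to[0,1]$. It defines a measure $\cM[\omega]$ on the circle by
\begin{equation}\label{M}
\la\cM[\omega],f\ra=\sum_\xi\omega(\xi)\mu_\ep(\xi)f(\xi)=\ep^3\sum_w\Big(\sum_{j\ge1}\omega(\ep jw)\Big)f(w).
\end{equation}
We denote by $\D_R$ the closed disc of radius $R$ centered at $0$.

\begin{lem}\label{transport}
Let $R\ge1$. There is a measurable map $\cT$ from a square containing $\D_{2R}$ to $\ep\Z^2\setminus\{0\}$ such that
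\[
|\cT y-y|\le\eta,\qquad 3c\,|\cT^{-1}(\xi)|=\mu_\ep(\xi)\quad\text{for }|\xi|\le R .
\]
Moreover, for every $f\in W^{1,1}$ on the circle,
\begin{equation}\label{W11}
\int_{\D_R}|f(\cT y)-f(y)|\,dy\le C\eta\|f\|_{W^{1,1}} .
\end{equation}
\end{lem}
The proof is given in the Appendix. The next lemma is the rigorous form of \eqref{stair}.

\begin{lem}\label{edge}
Let $W>0$, $\gamma\in[0,1]$ and $M=\sum_{j\ge1}\omega_j$, where $\omega_j\in[0,1]$, $\omega_j=1$ if $jW<1-\gamma$, and $\omega_j=0$ if $jW>1+\gamma$. For integers $m\ge0$, set
\begin{align*}
\sigma(m)&=\min(m,1)-M\mathbf 1_{\{m\le1\}}-Wm+MW,\\
S(m)&=\big(\lceil m/2\rceil-M\big)\big(1-(\lfloor m/2\rfloor+1)W\big),\\
F(m)&=\max\{S(i):0\le i\le m,\ i\equiv m \bmod 2\}.
\end{align*}
The last maximum is attained at some $i\le1+3/W$. If $m\ge2$ and $m'=m-2$, or if $m\le1$ and $m'\ge0$ is arbitrary, then
\[
\sigma(m)\le F(m)-F(m')+\gamma\,\#\{j\ge1:|jW-1|\le\gamma\}.
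\]
\end{lem}
\begin{proof}
The sequence $m,m-2,\dots$, stopped at $0$ or $1$, has $J=\lfloor m/2\rfloor+1$ terms. Exactly $\bar m=\lceil m/2\rceil$ of them are positive, and their sum is $J\bar m$. Hence
\[
\sigma(m)+\sigma(m-2)+\dots=\bar m-M-WJ\bar m+JMW=S(m).
\]
Let $j_0$ be the number of $j$ with $jW<1-\gamma$, and $j_1$ the number of $j$ with $|jW-1|\le\gamma$. Then $j_0\le M\le j_0+j_1$, while $J-1\le\bar m\le J$. If $J\le j_0$ or $J>j_0+j_1$, the product $S(m)=(\bar m-M)(1-JW)$ is nonpositive. Otherwise $|\bar m-M|\le j_1$ and $|1-JW|\le\gamma$. Thus $F\le\gamma j_1$ everywhere. Since $\sigma(m)=F(m)$ for $m\le1$, this settles the case $m\le 1$.

For $m\ge2$, the function $\sigma(m)=1-W(m-M)$ is decreasing. Therefore $F(m)-F(m-2)=\max(\sigma(m),0)$, which settles the other case. Finally, $M\le2/W$, so $\sigma(m)\le0$ for $m\ge\max(2,3/W)$.
\end{proof}

We compare the peeling with test objects, given for $0\le k\le\bar k$. They consist of weights $\omega_k$, continuous functions $V_k$ on the circle, and Lipschitz functions $G_k$ such that $LG_k$ is a measure. Writing $\Delta$ for the increment from $k$ to $k+1$, we assume that, for some $\gamma\in[0,1]$:
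\begin{itemize}
\item[(A1)] $1/B\le V_k\le B$ on the circle, $\omega_k(\xi)=1$ if $V_k(\xi)<1-\gamma$, and $\omega_k(\xi)=0$ if $V_k(\xi)>1+\gamma$;
\item[(A2)] $\sum_k|\Delta V_k|\le B$ at each point of the circle, and $\sum_k\sum_\xi|\Delta\omega_k(\xi)|\le B\ep^{-2}$;
\item[(A3)] $\|\Delta G_k\|_\infty\le B\ep^4$, and the total variations of the measures $L\Delta G_k$ add up to at most $B$.
\end{itemize}

\begin{prop}\label{energy}
In the setting of Lemma \ref{apriori}, let $t_{\bar k}\le t_*$ and assume (A1)--(A3). Set\[
u_k=h_k-G_k,\qquad\psi_k=\cM[\omega_k]-LG_k,\qquad\phi_k=V_k+\ep^{-4}\Delta G_k .
\]
Then, with sums over $0\le k<\bar k$ and $C$ depending only on $B$,
\begin{multline}\label{ineq}
A(u_0)-A(u_{\bar k})+\sum_k\la\psi_k,\Delta u_k\ra\\
\le\ep^4\sum_k\la Lu_k-\psi_k,\phi_k\ra
+\gamma\ep^6\sum_k\#\{\xi:|V_k(\xi)-1|\le\gamma\}+C\ep^3 .
\end{multline}
\end{prop}
\begin{proof}
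Let $M_k(w)=\sum_j\omega_k(\ep jw)$ and $W_k(w)=\ep V_k(w)$. We evaluate in two ways the finite sum
\[
I=\sum_k\sum_w\big[\min(m_k,1)-M_kd_k-W_km_k+M_kW_k\big](w).
\]

Fix $w$. By (A1), the pair $(M_k(w),W_k(w))$ satisfies the hypotheses of Lemma \ref{edge}; let $\sigma_k,S_k,F_k$ be the associated functions. By \eqref{rule}, the bracket is at most $\sigma_k(m_k)$. If $\ep|w|>2B$, then $W_k>2$ and $M_k=0$, so $\sigma_k\le0$. Otherwise put $q=1/(\ep|w|)\ge1/(2B)$. Then $M_k\le Cq$, $W_k\le C/q$, and only arguments $i\le Cq$ matter in the definition of $F_k$. The formula for $S_k$ gives, for every $m$,
\[
|F_k(m)|\le Cq,\qquad|\Delta F_k(m)|\le C|\Delta M_k(w)|+Cq|\Delta V_k(\arg w)| .
\]
We apply Lemma \ref{edge} with $(m,m')=(m_k,m_{k+1})$, as \eqref{rule} allows, and sum by parts in $k$. We then sum over $w$, using (A2) and $\sum_{\ep|w|\le2B}q\le C\ep^{-2}$. This yields
\begin{equation}\label{I}
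I\le C\ep^{-2}+\gamma\sum_k\#\{\xi:|V_k(\xi)-1|\le\gamma\}.
\end{equation}

On the other hand, $\sum_w\min(m_k,1)$ is the number of edges of $P_k$, hence the number of lattice points removed at step $k$. By \eqref{Lh} and \eqref{M},
\[
\ep^6I=A(h_0)-A(h_{\bar k})+O(\ep^3)+\sum_k\Big[\la\cM[\omega_k],\Delta h_k\ra-\ep^4\la Lh_k-\cM[\omega_k],V_k\ra\Big].
\]
Substituting $\cM[\omega_k]=LG_k+\psi_k$ and $\ep^4V_k=\ep^4\phi_k-\Delta G_k$, the bracket becomes
\[
\la LG_k,\Delta h_k\ra+\la Lu_k,\Delta G_k\ra+\la\psi_k,\Delta u_k\ra-\ep^4\la Lu_k-\psi_k,\phi_k\ra .
\]
The first two terms add up to
\[
\Delta\big(A(h_k)-A(u_k)\big)-\la L\Delta G_k,\Delta h_k-\tfrac12\Delta G_k\ra .
\]
By (A3) and Lemma \ref{apriori} (ii), the sum over $k$ of the last pairing is $O(\ep^3)$. Together with \eqref{I}, this proves \eqref{ineq}.
\end{proof}

\subsection{Proof of the main result}
We begin with an estimate for short times.

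\begin{prop}\label{short}
Let $H$ solve the equation in \eqref{flow} on $[0,1/B]$, with $v\ge1/B$ and $\|v\|_{C^2}\le B$. Let $P_0$ be a convex lattice polygon such that $\|h_0-H(0)\|_{H^1}\le B\eta$. There exist $t_*,C>0$, depending only on $B$, such that
\[
\|h_k-H(t_k)\|_{H^1}\le C\eta\qquad\text{for }t_k\le t_* .
\]
\end{prop}
\begin{proof}
The radius of curvature $LH$ is bounded above and below, so Lemma \ref{apriori} applies to $Q=P_0/n$. The constants below do not change when $t_*$ is decreased. Let $U$ be the maximum of $\|h_k-H(t_k)\|_{H^1}$ for $t_k\le t_*$, and let it be attained at $\bar k$. Put $f_*=h_{\bar k}-H(t_{\bar k})$.

The form $-A$ does not control the Fourier modes $0,\pm1$. We compensate for this by perturbing the velocity. Let $\psi$ be the projection of $f_*$ on these modes. By Lemma \ref{apriori} (iii), $|\psi|\le\frac12\min LH$ if $t_*$ is small. Define $\hat v$ by
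\[
c\,\hat v^{-3}=LH+\psi .
\]
Then $\hat v\ge1/C$, $\|\hat v\|_{C^2}\le C$ and $\|\hat v(t)-v(t)\|_{H^1}\le CU$.

Choose a smooth nonincreasing function $\vartheta$, equal to $1$ on $[0,1-\eta]$ and to $0$ on $[1+\eta,\infty)$, with $|\vartheta'|\le C\eta^{-1}$, $|\vartheta''|\le C\eta^{-2}$ and $\int_0^\infty r^2\vartheta(r)\,dr=1/3$. Apply Lemma \ref{transport} with $R$ so large that $\vartheta(\hat v(t,\cdot))$ is supported in $\D_{R-1}$. For $|\xi|\le R$, let $\omega(t,\xi)$ be the mean value of $\vartheta(\hat v(t,\cdot))$ on $\cT^{-1}(\xi)$, and let $\omega(t,\xi)=0$ otherwise.

\medskip
{\bf Claim 1:} We have $\cM[\omega(t)]=L(H+\chi)+\psi+\beta$, where $\beta(t)$ is a first harmonic and, at every time,
\[
\|\chi\|_{H^1}+\|\chi_t\|_\infty+\|\beta\|_\infty+\|\beta_t\|_\infty\le C\eta,\qquad\|\chi_{tt}\|_\infty\le C .
\]

Let $\nu(t)=\cM[\omega(t)]-c\,\hat v^{-3}$. Integration in polar coordinates gives
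\[
\la\nu(t),f\ra=3c\int\vartheta(\hat v(t,y))\,\big(f(\cT y)-f(y)\big)\,dy .
\]
By \eqref{W11}, this is at most $C\eta\|f\|_{W^{1,1}}$. For $i=1,2$, the $i$-th time derivative of $\vartheta(\hat v)$ is $O(\eta^{-i})$ and is supported in a set of area $O(\eta)$. Hence $|\la\partial_t^i\nu,f\ra|\le C\eta^{2-i}\|f\|_{W^{1,\infty}}$. The claim follows from \eqref{green}, with $\chi=L^{-1}\nu$ and $\beta=\nu-L\chi$.

\medskip
We now choose
\[
G_k=(H+\chi)(t_k),\quad\omega_k=\omega(t_k),\quad\phi_k=(\hat v-v)(t_k),\quad V_k=\phi_k-\ep^{-4}\Delta G_k .
\]

{\bf Claim 2:} Assumptions (A1)--(A3) hold with $\gamma=C\eta$ and a larger $B$. The term containing $\gamma$ in \eqref{ineq} is at most $C\eta^2$.

By Claim 1, $V_k=\hat v(t_k)+O(\eta)$ and $|\Delta V_k|+|\Delta G_k|\le C\ep^4$. Since $\hat v$ is Lipschitz and $|\cT y-y|\le\eta$, (A1) follows. Comparing the number of points with an area, and using $\ep\le\eta$, we get
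\[
\#\{\xi:|\hat v(t,\xi)-1|\le C\eta\}\le C\eta\ep^{-2}.
\]
The derivative $\partial_t\omega$ is $O(1/\eta)$ at these points and vanishes at the others. This gives (A2), and also (A3) because $L\Delta G_k=\Delta\cM[\omega_k]-\Delta\beta(t_k)$. Finally, the term containing $\gamma$ is at most $C\eta\,\ep^6\ep^{-4}\,\eta\ep^{-2}=C\eta^2$.

\medskip
{\bf Claim 3:} $U^2\le Ct_*U^2+C\eta(U+\eta)$.

We use \eqref{ineq}, where $\psi_k=\psi+\beta(t_k)$. Note that $\|u_k\|_{H^1}\le U+C\eta$, and that both $u_0$ and $u_{\bar k}-f_*$ are $O(\eta)$ in $H^1$. A summation by parts for the terms containing $\beta$ gives
\[
\sum_k\la\psi_k,\Delta u_k\ra=\la\psi,f_*\ra+O\big(\eta(U+\eta)\big).
\]
The first sum on the right of \eqref{ineq} is at most $Ct_*U(U+\eta)$. Therefore
\[
\la\psi,f_*\ra-A(f_*)\le Ct_*U^2+C\eta(U+\eta).
\]
The left side is a quadratic form in $f_*$. Its Fourier multiplier is $\frac12$ for $j=0$, $1$ for $|j|=1$, and $\frac12(j^2-1)$ for $|j|\ge2$. This is at least $\frac3{10}(1+j^2)$ in all cases, and Claim 3 follows.

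\medskip
For $t_*$ small, Claim 3 gives $U\le C\eta$.
\end{proof}

To reach the extinction time, we label the sets by their remaining lifetime, counted in steps. For $\tau\le Tn^{4/3}$, let $\mathbf K_\tau=nK_{T-\tau n^{-4/3}}$. By Theorem \ref{andrews} and comparison with circles, the sets $\tau^{-3/4}\mathbf K_\tau$, $\tau>0$, are uniformly smooth, with curvature bounded above and below.

\begin{lem}\label{iterate}
Let $0<\kappa<1$. Suppose that there are $t_*\in(0,\frac12]$, $\tau_*$ and $C$, independent of $n$, such that for $\tau\ge\tau_*$ the peeling of $\mathbf K_\tau$ satisfies
\[
d_H(P_k,\mathbf K_{\tau-k})\le C\tau^{\frac34(1-\kappa)}\qquad\text{for }0\le k\le t_*\tau .
\]
Then $\cE_K(n)=O(n^{-\kappa})$.
\end{lem}
\begin{proof}
Let $\alpha=1-3\kappa/4\in(0,1)$. The normal velocity of $\mathbf K_\tau$ is at least $\tau^{-1/4}/C$. For $\tau_*$ large, the hypothesis therefore gives
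\[
\mathbf K_{\tau-k-C\tau^\alpha}\cap\Z^2\subset P_k\subset\mathbf K_{\min(\tau,\,\tau-k+C\tau^\alpha)} .
\]
Start from $\tau_0^\pm=Tn^{4/3}$ and set $\tau_{i+1}^\pm=\tau_i^\pm-\lfloor t_*\tau^\pm_i\rfloor\pm C(\tau_i^\pm)^\alpha$, stopping as soon as $\tau_i^\pm<\tau_*$. By monotonicity, we can iterate the outer inclusion along $(\tau_i^+)$ and the inner one along $(\tau_i^-)$. Both sequences decrease geometrically if $\tau_*$ is large. So the accumulated error is $O((\tau_0^\pm)^\alpha)=O(n^{4/3-\kappa})$ steps.

The set $\mathbf K_{\tau_*}$ has bounded lifetime and contains a bounded number of lattice points. The last stage therefore adds $O(1)$ steps to the error.
\end{proof}

By Lemma \ref{apriori} (i), Proposition \ref{short} applies to the peeling of $\mathbf K_\tau$, with $\tau^{3/4}$ in place of $n$ and with a constant $B$ independent of $\tau$ and $n$. The $H^1$ norm controls the uniform norm, so the hypothesis of Lemma \ref{iterate} holds with $\kappa=(1-\delta)/3$. This proves the bound on $\cE_K(n)$ in Theorem \ref{main}. The two other statements follow from it, by Lemma \ref{apriori} (i) and because $\mathbf K_\tau$ contains a lattice point for $\tau$ large. \qed

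\section{The circle and the zeros of the zeta function}\label{sec:disc}
\subsection{The main result}
In this section $K=\D_1$. Then $K_t$ is the disc of radius $r(t)=(1-t/T)^{3/4}$, where $T=\frac34c^{-1/3}$, and $v=(c/r)^{1/3}$. Let
\[
\kappa^*=\sup\{\kappa:\cE_{\D_1}(n)=O(n^{-\kappa})\},\qquad\Theta=\sup\{\Re s:\zeta(s)=0\}\in[\tfrac12,1].
\]

\begin{thm}\label{disc}
We have
\begin{itemize}
\item[(i)] $\displaystyle\kappa^*\ge\frac13+\frac{1-\Theta}{3(7-3\Theta)}$;
\item[(ii)] $\displaystyle\kappa^*\le\frac13+\frac{1-\Theta}3$, provided that $\Theta>\frac67$.
\end{itemize}
In particular, $\kappa^*>1/3$ if and only if $\Theta<1$.
\end{thm}

Under the Riemann hypothesis, (i) gives $\kappa^*\ge4/11$. We do not determine $\kappa^*$ in that case.

\subsection{Preliminary results}
Fix $R\geq 1$. We call $(\omega,D)$ a \emph{pair} if $D\subset\D_R$ is compact, convex and symmetric about $0$, and $\omega$ is an even weight equal to $1$ in the interior of $D$ and to $0$ outside $D$. With $f_\theta(y)=|y_1\sin\theta-y_2\cos\theta|$, set
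\[
Z_\ep[\omega](\theta)=\frac14\sum_\xi\omega(\xi)\mu_\ep(\xi)f_\theta(\xi),\qquad Z[D](\theta)=\frac{3c}4\int_Df_\theta(y)\,dy .
\]
These are $\pi$-periodic support functions. Since $L|\sin|$ has masses $2$ at $0$ and at $\pi$,
\[
LZ_\ep[\omega]=\cM[\omega],\qquad\la LZ[D],f\ra=3c\int_Df(y)\,dy .
\]
In particular, if $D=\{V\le1\}$ has gauge $V$, then $LZ[D]=cV^{-3}$. We write
\[
\chi[\omega,D]=Z_\ep[\omega]-Z[D],\qquad\chi_\rho=\chi[\mathbf 1_{\D_\rho},\D_\rho]\quad(1/R\le\rho\le R).
\]

\begin{lem}\label{poisson}
Let $(\omega,D)$ be a pair with $d_H(D,\D_\rho)\le e\le\rho/2$. Let $d\ge1$ be an integer with $b=d\ep\le1$. Then, for every $\theta$,
\[
\Big|b^2\sum_{\xi\in b\Z^2\setminus\{0\}}\omega(\xi)f_\theta(\xi)-\int_Df_\theta\Big|\le C\big(b^{4/3}+be^{1/4}\big).
\]
\end{lem}
This variant of the classical estimate for the circle problem is proved in the Appendix. We combine it with \eqref{g}, separating small and large divisors as is customary for primitive points; see \cite{hn}.

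\begin{lem}\label{sums}
For every pair $(\omega,D)$, the following estimates hold:
\begin{itemize}
\item[(i)] $\|\chi[\omega,D]\|_{W^{1,\infty}}\le C\eta$;
\item[(ii)] if $d_H(D,\D_\rho)=O(\eta^{4/7})$, then $\|\chi[\omega,D]-\chi_\rho\|_\infty=O(\eta^{8/7})$;
\item[(iii)] if $a<(1-\Theta)/(7-3\Theta)$, then $\|\chi_\rho\|_\infty\le C\ep^{1+a}$.
\end{itemize}
\end{lem}
\begin{proof}
We have
\[
\la L\chi[\omega,D],f\ra=3c\int\big(\omega(\cT y)f(\cT y)-\mathbf 1_D(y)f(y)\big)dy ,
\]
and $\omega(\cT y)=\mathbf 1_D(y)$ unless $y$ is within distance $\eta$ of $\partial D$. So (i) follows from \eqref{W11} and \eqref{green}.

By \eqref{g},
\begin{equation}\label{mobius}
4\chi[\omega,D](\theta)=\sum_{d\ge1}g(d)\Big(\ep^2\sum_{z\ne0}\omega(d\ep z)f_\theta(d\ep z)-\frac1{d^2}\int_Df_\theta\Big).
\end{equation}
Let $e=d_H(D,\D_\rho)$ and $1\le X\le1/\ep$. By Lemma \ref{poisson}, the terms $d\le X$ contribute at most
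\begin{equation}\label{smalld}
C\ep^{4/3}X^{1/3}+C\ep e^{1/4}\log(1/\ep).
\end{equation}
Now replace $(\omega,D)$ with $(\mathbf 1_{\D_\rho},\D_\rho)$ in the terms $d>X$. The integrals change in total by $O(e/X)$. In the sums, only the points with $\big|d\ep|z|-\rho\big|\le e$ are affected. Counting the values of $d$ for each $z$, we see that the change is at most
\[
C\ep^2\sum_{0<|z|\le C/(\ep X)}\Big(1+\frac e{\ep|z|}\Big)\le C\Big(\frac1{X^2}+\frac eX\Big).
\]
The choice $X=\ep^{-4/7}$ proves (ii).

For (iii), recall that the partial sums of the M\"obius function up to $x$ are $O(x^{\Theta'})$ for every $\Theta'>\Theta$; see \cite[Chapter XIV]{t}. The same holds for $g$, which is the Dirichlet convolution of the M\"obius function with $d\mapsto1/d$. Take $\Theta'$ close to $\Theta$. For the disc, the terms $d>X$ in \eqref{mobius} add up to
\[
\ep^3\sum_{0<|z|<\rho/(\ep X)}f_\theta(z)\sum_{X<d\le\rho/(\ep|z|)}d\,g(d)-\sum_{d>X}\frac{g(d)}{d^2}\int_{\D_\rho}f_\theta .
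\]
By partial summation, the inner sum is $O((\ep|z|)^{-1-\Theta'})$ and the whole expression is $O(X^{\Theta'-2})$. We add \eqref{smalld} with $e=0$ and choose $X=\ep^{-4/(7-3\Theta)}$.
\end{proof}

\subsection{Proof of the main result}
We first construct an exact solution of the law \eqref{stair}. Its initial state is chosen so as to cancel most of the corrector.

Let $\tilde\chi$ be a mollification of $\chi_{1/v(0)}$ at the scale $\ep^{1/7}$. By Lemma \ref{sums} (i),
\[
\|\tilde\chi-\chi_{1/v(0)}\|_\infty\le C\eta^{8/7},\qquad\|\tilde\chi\|_{C^i}\le C\eta\,\ep^{(1-i)/7}\quad(1\le i\le4).
\]
Define $V_*$ by $cV_*^{-3}=1-L\tilde\chi$. Then $V_*-v(0)$ is $O(\eta^{4/7})$ uniformly, and it tends to $0$ in $C^2$. Hence $V_*$ is the gauge of a symmetric convex set $D_*$, and $Z[D_*]=1-\tilde\chi$. By Lemma \ref{sums} (i) and (ii),
\begin{equation}\label{init}
\|Z_\ep[\mathbf 1_{D_*}]-1\|_{H^1}\le C\eta,\qquad\|Z_\ep[\mathbf 1_{D_*}]-1\|_\infty\le C\eta^{8/7}.
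\end{equation}

Let $\lambda=\ep^{4/3}$. We define weights $\omega(t)$ for $t\ge-\lambda$, starting from $\omega(-\lambda)=\mathbf 1_{D_*}$. Let $D_t$ be the convex hull of $\{\xi:\omega(t,\xi)>0\}$, and let $V(t)$ be its gauge. As long as $D_t$ has nonempty interior, $V(t)$ is convex and piecewise linear, so that
\[
\la LV(t),f\ra=\sum_{\xi\text{ vertex of }D_t}a_\xi f(\xi),\qquad a_\xi>0 .
\]
We let the weight of each vertex $\xi$ decrease at the rate $a_\xi/\mu_\ep(\xi)$, and keep the other weights fixed. When a weight reaches $0$, we update $D_t$ and continue. There are finitely many such events.

The sets $D_t$ decrease, so an interior point of $D_t$ has never been a vertex. Thus $(\omega(t),D_t)$ is a pair. Put $G(t)=Z_\ep[\omega(t)]$. By construction $LG_t=-LV$. Both functions are $\pi$-periodic, and therefore
\[
G_t=-V .
\]

{\bf Claim 1:} There is $t_*>0$, independent of $\ep$, such that the construction is defined on $[-\lambda,2t_*]$, with $1/C\le V\le C$ on the circle.

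The lower bound follows from $D_t\subset D_*$. As long as $G\ge1/2$, Lemma \ref{sums} (i) gives $Z[D_t]\ge1/3$. The area of $D_t$ is then bounded below, so $D_t\supset\D_{1/C}$ and $V\le C$. By \eqref{init} and $G_t=-V$, this lasts for a time independent of $\ep$.

\medskip
The convex functions $V(t)$ are thus uniformly Lipschitz, and the bounds \eqref{init} also hold for $G(0)$. Let $Q^n$ be the polygon with support function $G(0)$. In the next claims, $h_k$ refers to the peeling of $nQ^n$, and $t_*<T/4$ is decreased when needed.

\medskip
{\bf Claim 2:} $\|h_k-G(t_k)\|_{H^1}\le C\ep^{4/3}$ for $t_k\le t_*$.

For each choice of sign, apply Proposition \ref{energy} with $\gamma=0$, evaluating $\omega$, $V$ and $G$ at the times $t_k\pm\lambda$. Assumptions (A2) and (A3) hold because $V$ increases in time, while $\omega$ and $LG$ decrease. Here $\psi_k=0$ and $-\Delta V_k\le\phi_k\le0$. Since $Lh_k\ge0$ and $0\le LG_k\le LG(-\lambda)$,
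\[
\sum_k\la Lu_k,\phi_k\ra\le\Big\la LG(-\lambda),\sum_k\Delta V_k\Big\ra\le C .
\]
Hence the functions $u_k^\pm=h_k-G(t_k\pm\lambda)$ satisfy $A(u_k^\pm)\ge A(u_0^\pm)-C\ep^3$.

The function $\pm(G(0)-G(\pm\lambda))$ is the integral of $V$ over an interval of length $\lambda$. It is therefore the support function of a convex set containing $\D_{\lambda/C}$. By Lemma \ref{apriori} (i), it differs from $\pm u_0^\pm$ by $O(\ep^{3/2})=o(\lambda)$ in $H^1$. We obtain
\begin{equation}\label{cone}
A(u_k^\pm)\ge\lambda^2/C\qquad\text{for }t_k\le t_* .
\end{equation}

Let $\bar u_k^\pm$ be the mean value of $u_k^\pm$. Since $A(u_k^\pm)\le\pi(\bar u_k^\pm)^2$, we have $|\bar u_k^\pm|\ge\lambda/C$. These means change by $O(\ep^3)$ at each step, so they keep their initial signs: $\bar u_k^-<0<\bar u_k^+$. Consequently $\bar u_k^+\le\bar u_k^+-\bar u_k^-\le C\lambda$. The function $u_k^+$ is $\pi$-periodic, so it has no first harmonics. Then \eqref{cone} gives $\|u_k^+\|_{H^1}\le C\bar u_k^+\le C\lambda$, and the claim follows.

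\medskip
{\bf Claim 3:} $\|V(t)-v(t)\|_\infty\le C\eta^{4/7}$ for $0\le t\le t_*$.

Proposition \ref{short}, Claim 2 and Lemma \ref{sums} (i) give $\|Z[D_t]-r(t)\|_{H^1}\le C\eta$. Applying $L$, we find
\[
|\la V^{-3}-v^{-3},f\ra|\le C\eta\|f\|_{H^1}.
\]
Let $e=\|V(t)-v(t)\|_\infty$. Since $V''\ge-C$ and $V$ oscillates by at most $2e$ on the circle, $|V'|\le C\sqrt e$. Hence, on an arc of length $\sqrt e/C$, the function $V-v$ has constant sign and modulus at least $e/2$. Taking for $f$ the tent function of height $1$ on this arc, we get $e^{3/2}\le C\eta e^{-1/4}$, as claimed.

\medskip
{\bf Claim 4:} On $[0,t_*]$, the function $u=G-r$ solves, in the sense of distributions,
\begin{equation}\label{heat}
3c\,v^{-4}u_t=L(u-\Psi),
\end{equation}
where $\|\Psi(t)-\chi_{1/v(t)}\|_\infty\le C\eta^{8/7}$ and $\|\Psi(t)\|_{W^{1,\infty}}\le C$.

Since $u_t=v-V$, Claim 3 gives
\[
L\big(u-\chi[\omega(t),D_t]\big)=c(V^{-3}-v^{-3})=3c\,v^{-4}u_t+q,\qquad|q|\le C\eta^{8/7},
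\]
where $q$ is $\pi$-periodic. We take $\Psi=\chi[\omega(t),D_t]+L^{-1}q$ and use Lemma \ref{sums} (i) and (ii).

\medskip
From now on $0<a<1/7$, and $\delta$ is so small that $\eta^{8/7}\log(1/\ep)\le\ep^{1+a}$ for small $\ep$. Consider the property
\begin{equation}\label{Sa}
\max_{t_k\le t'}\|h_k-r(t_k)\|_\infty=O(\ep^{1+a})\quad\text{for some fixed }t'>0 .
\end{equation}

{\bf Claim 5:} Property \eqref{Sa} holds for the peelings of $nQ^n$ if and only if it holds for those of $\D_n$.

Let $n_\pm=n(1\pm C\eta^{8/7})$ with $C$ large. By \eqref{init},
\[
n_-Q^{n_-}\subset\D_n\subset n_+Q^{n_+},\qquad\D_{n_-}\subset nQ^n\subset\D_{n_+}.
\]
For $t_k\le T/2$, the radius $nr(t_k)=(n^{4/3}-k/T)^{3/4}$ changes by $O(n\eta^{8/7})$ when $n$ is replaced by $n_\pm$. The claim follows by monotonicity.

\medskip
\noindent{\bf Proof of (i).} If $\Theta=1$, this is Theorem \ref{main}. Otherwise let $a<(1-\Theta)/(7-3\Theta)$, and note that this bound is at most $1/11$. After a smooth change of time, \eqref{heat} reads $u_s=Lu-L\Psi$. For bounded $s$, the heat kernel estimates give
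\[
\|Le^{sL}f\|_\infty\le C\min\big(s^{-1}\|f\|_\infty,\ s^{-1/2}\|f\|_{W^{1,\infty}}\big).
\]
We use Duhamel's formula, with the first bound for $s\ge\ep^4$ and the second one for $s<\ep^4$. We obtain
\[
\|u(t)\|_\infty\le C\|u(0)\|_\infty+C\log(1/\ep)\sup_{[0,t_*]}\|\Psi\|_\infty+C\ep^2 .
\]
This is $O(\ep^{1+a})$, by \eqref{init}, Claim 4, and Lemma \ref{sums} (iii) applied with a slightly larger $a$. By Claims 2 and 5, the discs satisfy \eqref{Sa}. All the sets $\mathbf K_\tau$ are discs centered at $0$, so Lemma \ref{iterate} gives $\kappa^*\ge(1+a)/3$. \qed

\medskip
\noindent{\bf Proof of (ii).} It suffices to show that $\cE_{\D_1}(n)=O(\ep^{1+a})$, with $0<a<1/7$, implies $\Theta\le1-a$. Under this hypothesis the discs satisfy \eqref{Sa}. By Claims 5 and 2, $\|u(t)\|_\infty=O(\ep^{1+a})$ on a fixed interval $[0,t']$.

Let $\mathcal I$ be the image of $(0,t')$ under the diffeomorphism $t\mapsto1/v(t)$. Let $\varphi\in C_c^\infty(\mathcal I)$, and let $p$ be a smooth $\pi$-periodic function, possibly complex. We test \eqref{heat} against $p(\theta)\,\varphi(1/v(t))\,(1/v)'(t)$ and move all derivatives onto the test function. By Claim 4,
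\[
\int\varphi(\rho)\,\la L\chi_\rho,p\ra\,d\rho=O(\ep^{1+a}).
\]
With $\Phi(x)=x\int_x^\infty\varphi$, this means that, for some constant $C_0$,
\[
\Sigma(\ep):=\sum_{z\ne0}\frac{p(\arg z)}{\gcd z}\,\Phi(\ep|z|)=C_0\ep^{-2}+O(\ep^{a-1})\qquad\text{as }\ep\to0 .
\]
The function $\Sigma$ vanishes for large $\ep$. So its Mellin transform extends holomorphically to $\{\Re s>1-a\}\setminus\{2\}$. For $\Re s>2$, this transform equals
\begin{equation}\label{mellin}
\int_0^\infty\Sigma(\ep)\ep^{s-1}d\ep=\frac{\int x^{s+1}\varphi(x)\,dx}{s+1}\,\frac{\zeta(s+1)}{\zeta(s)}\,E_p(s),
\end{equation}
where $E_p(s)=\sum_{z\ne0}p(\arg z)|z|^{-s}$.

To continue $E_p$, subtract from each term the integral of $p(\arg y)|y|^{-s}$ over the unit square centered at $z$. The differences are $O(\|p\|_{C^2}|z|^{-\Re s-2})$. The integrals add up to $(s-2)^{-1}\int p(\theta)\,\varrho(\theta)^{2-s}d\theta$, where $\varrho$ is the radial function of $[-\frac12,\frac12]^2$. This continues $E_p(s)$ to $\{\Re s>0\}\setminus\{2\}$, holomorphically in $s$ and in $p\in C^2$.

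Suppose that $\zeta(s_0)=0$ with $1-a<\Re s_0<1$. Choose $\varphi$ such that $\int x^{s_0+1}\varphi\ne0$. Since $\zeta(s_0+1)\ne0$, \eqref{mellin} forces $E_p(s_0)=0$ for every $p$. Take $p=(\cos^2\theta+Y^2\sin^2\theta)^{-s_0/2}$. It follows that the Epstein zeta function $\sum_{z\ne0}(z_1^2+Y^2z_2^2)^{-s/2}$ vanishes at $s_0$ for every $Y>0$. But by the Chowla--Selberg formula \cite{sc}, its value at $s_0$ is
\[
2\zeta(s_0)+2\sqrt\pi\,\frac{\Gamma((s_0-1)/2)}{\Gamma(s_0/2)}\,\zeta(s_0-1)\,Y^{1-s_0}+o(1)\qquad\text{as }Y\to\infty .
\]
This is unbounded, because $\zeta$ has no zero with real part in $(-1,0)$. The contradiction proves that $\Theta\le1-a$. \qed

\appendix
\section{}

\noindent{\bf Proof of Lemma \ref{transport}.}
We use the dyadic scheme of Ajtai, Koml\'os and Tusn\'ady \cite{akt}, in lattice units. Let $N$ be a power of $2$ in $[8R/\ep,16R/\ep)$, and let $\Lambda=N^{\delta/2}$. Give the mass $1/\gcd z$ to each nonzero lattice point of $[-N/2,N/2)^2$.

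Let $S$ be a half-open dyadic subsquare of side $\ell\ge1$. For $d\le\ell$, it contains $\ell^2/d^2+O(\ell/d)$ nonzero points of $d\Z^2$. For $d>\ell$, it contains at most one. When it does, $d$ divides one of the at most $2\ell$ nonzero integers which occur as coordinates in $S$. By the divisor bound, this happens for $O(\ell\Lambda)$ values of $d$. By \eqref{g}, the mass of $S$ is therefore
\[
3c\,\ell^2+O(\ell\Lambda).
\]

Let $\nu_\ell$ be the measure obtained by spreading uniformly the mass of each dyadic square of side $\ell$. Its density is $3c+O(\Lambda/\ell)$. It lies in $[2c,4c]$ for $\ell\ge\ell_0$, where $\ell_0=O(\Lambda)$ is a suitable power of $2$. We compose three kinds of maps.
\begin{itemize}
\item A dilation of ratio $1+O(\Lambda/N)$ sends the measure $3c\,dy$ on a square to $\nu_N$.
\item For $\ell\ge\ell_0$, cut each square of side $2\ell$, by one vertical segment and then two horizontal ones, into four rectangles whose $\nu_{2\ell}$-masses are the masses of its four subsquares. Map each rectangle affinely onto the corresponding subsquare. This sends $\nu_{2\ell}$ to $\nu_\ell$.
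\item Divide each square of side $\ell_0$ into sets whose $\nu_{\ell_0}$-masses are those of its lattice points, and send each set to the corresponding point.
\end{itemize}
Each map moves points by $O(\Lambda)$. The composition moves them by $O(\Lambda\log N)\le\ep^{-\delta}$. Rescaling by $\ep$ gives $\cT$.

It remains to prove \eqref{W11}. The disc $\D_{2\eta}$ contributes $O(\eta^3\|f\|_\infty)$. For $|y|>2\eta$,
\[
|f(\cT y)-f(y)|\le\eta\|f\|_\infty+|y|\int_{|\theta-\arg y|\le2\eta/|y|}|f'(\theta)|\,d\theta ,
\]
and we integrate in polar coordinates. \qed

\medskip
\noindent{\bf Proof of Lemma \ref{poisson}.}
Write $f=f_\theta$. We may assume that $b$ is small. We first show that, for large $|p|$,
\begin{equation}\label{fourier}
\Big|\int_Df(y)\exp(-2\pi ip\cdot y)\,dy\Big|\le\frac{C\ell}{|p|},\qquad\ell=\Big(e+\frac1{|p|}\Big)^{1/2}.
\end{equation}
Take the $y_1$ axis along $p$ and integrate by parts in $y_1$. The interior term is $O(|p|^{-2})$, because $\mathbf 1_D\nabla f$ has bounded variation. The boundary term has modulus
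\[
\frac1{2\pi|p|}\Big|\oint_{\partial D}f\exp(-2\pi i|p|y_1)\,dy_2\Big| .
\]
The two caps of $D$ of depth $1/|p|$ in the directions $\pm p$ lie in caps of $\D_{\rho+e}$ of depth $2e+1/|p|$. Their arcs thus contribute $O(\ell)$ to the integral. The rest of $\partial D$ consists of two graphs over the $y_1$ axis. By convexity, their slopes are monotone and bounded by $C|p|\ell$. A second integration by parts shows that they also contribute $O(\ell)$. This proves \eqref{fourier}.

Let $k_s\ge0$ be a standard mollifier supported in $\D_s$, and let $D_\pm=(1\pm Cs)D$. Since $f$ is nonnegative and $1$-Lipschitz,
\[
(f\mathbf 1_{D_-})*k_s-s\mathbf 1_D\le\omega f\le(f\mathbf 1_{D_+})*k_s+s\mathbf 1_D\qquad\text{on }b\Z^2,
\]
where $\omega f$ is taken to be $0$ at the origin. We apply Poisson's formula to the two convolutions, and use \eqref{fourier} for $D_\pm$. The quantity to be estimated is at most
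\[
Cs+C\sum_{z\ne0}\frac b{|z|}\Big(e+\frac b{|z|}\Big)^{1/2}\Big(1+\frac{s|z|}b\Big)^{-2}
\le C\Big(s+\frac{b^2e^{1/2}}s+\frac{b^2}{s^{1/2}}\Big).
\]
We conclude by choosing $s=b^{4/3}+be^{1/4}$. \qed

\end{document}
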